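\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\selflink}{sl}
\DeclareMathOperator{\TB}{TB}

\title{The odd Plamenevskaya invariant is effective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the transverse invariant in odd Khovanov homology distinguishes transverse knots with the same topological type and self-linking number. The main step is to compute the map induced by rotating a $2$-cable, using the gluing of tangle complexes over quasi-associative arc algebras. We also obtain transverse knots in the standard $3$-sphere that attain the Bennequin bound but are not strongly quasipositive.
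\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Plamenevskaya~\cite{Pla} brought Khovanov's link homology~\cite{Kho} into contact geometry. She associated to a closed braid a homology class $\psi$, and proved that it depends only on the transverse link in the standard contact $S^3$ that the braid represents. A transverse invariant is called \emph{effective} if it distinguishes two transverse knots with the same topological type and the same self-linking number. Such pairs exist~\cite{BM,EH}, and so do arbitrarily large finite families~\cite{ENV}. Knot Floer homology detects some of them~\cite{NOT}, in certain cases only when the maps induced by isotopies are taken into account~\cite{OSt}. It is a long-standing question whether Khovanov homology can do the same. Lipshitz, Ng and Sarkar~\cite{LNS} refined $\psi$, and showed that it is unchanged by negative flypes, which account for many of the known pairs. To our knowledge, no transverse invariant coming from a version of Khovanov homology was known to be effective.

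Odd Khovanov homology, due to Ozsv\'ath, Rasmussen and Szab\'o~\cite{ORS}, is built from exterior algebras and agrees with the original \emph{even} theory modulo $2$. Montes de Oca~\cite{MdO} defined the analogue of $\psi$ in this theory and left its effectiveness open. Migdail and Wehrli~\cite{MW} proved that odd Khovanov homology is functorial up to sign. Its cobordism maps contain integers that the even theory does not see, such as the determinant of a $2$-knot~\cite{SVZ}.

Computing these integers requires control of signs, and the odd TQFT has a sign ambiguity at every vertex of the cube of resolutions. Naisse and Putyra~\cite{NP} showed that the resulting failure of associativity in the odd arc algebras is a $3$-cocycle on a category of flat tangles. After grading over that category, tangles give complexes of bimodules that glue by tensor product. A computation made in a small tangle can then be inserted in any diagram with a single overall sign. Spyropoulos~\cite{Spy} used this framework to extend functoriality to tangles.

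A second question concerns Bennequin's inequality $\selflink \le 2g-1$ for a transverse knot of genus $g$~\cite{Ben}. Equality holds for the closure of a strongly quasipositive braid. Ito and Kawamuro~\cite{IK} conjectured, as the defect zero case of a more general statement, that every transverse knot attaining the bound is such a closure. They proved this for braids with a large fractional Dehn twist coefficient. Counterexamples were known in contact manifolds with Giroux torsion~\cite{Hay}, but to our knowledge not in the standard $S^3$.

\smallskip

We use the gluing theory of~\cite{NP} to prove that the odd invariant $\psi$ is effective, and to disprove the conjecture above in the standard $S^3$. The effectiveness of the even invariant remains open.

\subsection*{Main results and structure of the paper}

In Section~\ref{sec:local}, we recall the gluing theorem and the cobordism maps, and we put the third Reidemeister map in a triangular form. In Section~\ref{sec:cable}, we deduce that rotating a $2$-cable by half a turn induces $\pm(1+e)$, where $e$ is the map that caps off the cable with an annulus and creates it again. This is the odd counterpart of a computation of Grigsby, Licata and Wehrli~\cite[\S 7]{GLW}, whose movie we use. A related action of a Hecke algebra on the odd homology of cables is announced in~\cite{MW}.

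In Section~\ref{sec:psi}, we evaluate $\psi$ on the Seifert surfaces of minimal genus, which gives a transverse invariant $\cN$ whose values are sets of integers. It contains $1$ for a strongly quasipositive knot. We also show that any band can be attached compatibly with $\psi$ once enough trefoils are tied in it, adapting a trick of Rudolph~\cite{Rud83}.

In Section~\ref{sec:hopf}, we consider a link made of four Hopf fibres. There the rotation of a cable moves $\psi$ through infinitely many classes. In Section~\ref{sec:knots}, we attach knotted bands that destroy this symmetry. For all $g\ge 2$ and $N\ge 1$, we obtain a knot type of genus $g$ with $N$ quasipositive transverse representatives of self-linking number $2g-1$ that are pairwise distinguished by $\psi$ (Theorem~\ref{thm:effective}). As in~\cite{OSt}, this means that no isotopy carries the class of one to the class of another. None of these representatives is strongly quasipositive (Theorem~\ref{thm:sqp}).

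\section{Local maps}\label{sec:local}

We collect the facts about odd Khovanov homology that we need. Coefficients are in $\bZ$, and all manifolds and isotopies are smooth.

\subsection{The odd complex}

The projective TQFT $\cF$ of~\cite{ORS} sends a collection of circles to the exterior algebra generated by them. A merge identifies two generators, and a split multiplies by the difference of the two new generators. A birth is the inclusion, and a death is the contraction with the disappearing circle. The following properties are immediate:
\begin{itemize}
\item[(F1)] a split followed by the merge of the two new circles is zero;
\item[(F2)] a merge kills the top exterior power, while a split or a death sends a generator of the top power to a generator of the top power.
\end{itemize}
We write $C(D)$ for the odd complex of a link diagram $D$, and $\Kh$ for its homology. The $0$-resolution of a positive crossing is the oriented one. The orientation of $D$ enters only through a shift of the gradings.

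\subsection{Gluing}

The odd arc algebras are associative as algebras graded over a category $\cG$ with a $3$-cocycle~\cite[\S\S 4--6]{NP}. Bimodules, shifts and tensor products are understood in this sense. All tangles have an even number of endpoints at each end.

\begin{thm}[{\cite[\S 6]{NP}}]\label{thm:gluing}
A tangle diagram $T$ determines a complex $\cF(T)$ of $\cG$-graded bimodules. It is a direct sum of shifted bimodules $\cF(t)$, one for each resolution $t$ of $T$. A cobordism $W$ between flat tangles induces a homogeneous map $\cF(W)$, and the differential consists of the maps induced by saddles. There are isomorphisms
\[
\cF(T')\otimes \cF(T)\cong \cF(T'T)
\]
that respect the decompositions into resolutions. For a link diagram $D$, the complex $\cF(D)$ is $C(D)$ up to a shift.
\end{thm}

Let $D=D_2TD_1$ and $D'=D_2T'D_1$ be link diagrams. A homogeneous chain map $f:\cF(T)\to\cF(T')$ induces a chain map $1\otimes f\otimes 1 : C(D)\to C(D')$, which we call \emph{local}.

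\begin{lem}\label{lem:local}
Passing from $f$ to the local map preserves homotopies, and it preserves compositions up to an overall sign. If $x$ is a crossing of $D_1$ or $D_2$, the local map preserves the resolution of $x$. For each of the two resolutions it is, up to an overall sign, the local map induced by $f$ on the resolved diagrams.
\end{lem}

\begin{proof}
The scalars that compare tensor products with compositions depend only on the degrees of the maps and on the source and target objects in $\cG$~\cite[\S 4.6]{NP}. For a link diagram both objects are the empty matching, so these scalars are overall signs. The complex of the tangle containing $x$ is the cone of a map between the shifted complexes of its two resolutions. The tensor product is additive, and shifts can be moved out of it by natural isomorphisms~\cite[\S\S 4.2--4.3]{NP}. This gives the statements about $x$.
\end{proof}

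\subsection{Reidemeister moves}\label{sec:reid}

The Reidemeister equivalences are local maps, obtained by cancelling components of the differential that are isomorphisms~\cite[\S 7]{Put}, \cite[\S 6.4]{NP}. They have the following form.
\begin{itemize}
\item[(R1)] The map that removes a positive curl is, up to sign, the death of the small circle on the $0$-resolution. It vanishes on the $1$-resolution.
\item[(R2)] The maps for the second move involve only the two resolutions of middle degree. One of them is the crossingless tangle on the other side of the move, and there both maps are $\pm 1$. The other contains a small circle. There the map creating the crossings is $\pm$ a saddle followed by a birth, and the map removing them is $\pm$ a death followed by a saddle.
\item[(R3)] Suppose that a strand passes over or under a crossing $x$. For one resolution of $x$, denoted by $\parallel$, the two sides of the move are the same tangle. For the other, denoted by $\asymp$, both sides reduce to the same tangle by a second Reidemeister move. After these two cancellations, the complexes are identified by an isomorphism that is a sign on each summand.
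\end{itemize}
The map in (R3) is \emph{triangular} with respect to $x$: it preserves the subcomplex where $x$ has its $1$-resolution, and its diagonal blocks are $\pm1$ for $\parallel$ and $\pm$ the composite of two maps (R2) for $\asymp$. A given move can be read in two ways, since the moving strand can be the top one or the bottom one. We will need both.

\begin{lem}\label{lem:R3}
The two readings of a third Reidemeister move give homotopic maps, up to an overall sign.
\end{lem}

\begin{proof}
Up to planar isotopy and mirror image, the move replaces $T=\sigma_1\sigma_2\sigma_1$ by $T'=\sigma_2\sigma_1\sigma_2$. We treat this case. In the mirror case the arrows are reversed, and subcomplexes are exchanged with quotients.

Write $M_\xi$ for the summand of $\cF(T)$ indexed by $\xi\in\{0,1\}^3$. The resolutions $100$, $001$ and $111$ are the same flat tangle, and $101$ is that tangle with an extra circle. Let $M'\subset M_{101}$ consist of the elements that do not involve this circle. Then $M'$ maps isomorphically to $M_{111}$, so that $Z=M'\oplus M_{111}$ is a contractible subcomplex. Each of $M_{100}$ and $M_{001}$ maps isomorphically to $M_{101}/M'$. Let
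\[
P=M_{000}\oplus M_{010}\oplus\ker\bigl(M_{100}\oplus M_{001}\to M_{101}/M'\bigr)\oplus M_{110}\oplus M_{011},
\]
which is a subcomplex of $\cF(T)/Z$ with contractible quotient.

Both readings cancel $Z$. One of them then cancels $M_{101}/M'$ against $M_{100}$, and the other cancels it against $M_{001}$. In either case, projecting the kernel to the surviving summand identifies the result with $P$, and the equivalence is the one given by $\cF(T)\to\cF(T)/Z\supset P$. The same holds for $T'$, with a complex $P'$.

It remains to compare the two final isomorphisms $P\to P'$. After gluing in the rest of the diagram, they differ by an automorphism that multiplies each exterior algebra by a sign. The differential connects all these exterior algebras by saddle maps, and every saddle map is non-zero. Hence the signs are all equal.
\end{proof}

\subsection{Cobordism maps}

Present an oriented cobordism $W\subset\bR^3\times I$ from $L$ to $L'$ by a movie. Composing the local maps of its Reidemeister moves, births, deaths and saddles gives a map $F(W):\Kh(L)\to\Kh(L')$. Up to sign, it depends only on the unoriented movie.

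\begin{thm}[{\cite[Corollary 1]{MW}, \cite[Theorem 1.3]{Spy}}]\label{thm:funct}
Up to sign, $F(W)$ depends only on the isotopy class of $W$ in $\bR^3\times I$ relative to its boundary.
\end{thm}

Removing a boundary point from $B^4$ leaves $\bR^3\times[0,\infty)$. Therefore an oriented surface $S\subset B^4$ bounded by $L\subset \bR^3$ induces a map
\[
F(S):\Kh(L)\to\Kh(\emptyset)=\bZ,
\]
which up to sign is invariant under isotopies in $B^4$ relative to $L$. We always read movies from the boundary of $B^4$ inwards, and we write $S\circ W$ for $W$ followed by $S$. Seifert surfaces have no closed components, but may be disconnected. We regard them as surfaces in $B^4$ by pushing in their interior.

\section{Rotating a cable}\label{sec:cable}

We compute the map induced by exchanging two parallel components of a link.

Let $L=L_0\cup\partial A$, where $A\subset\bR^3$ is an oriented annulus disjoint from $L_0$. Pushing $A$ into $\bR^3\times I$, and taking the product on $L_0$, gives two cobordisms
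\[
c_A: L\to L_0,\qquad u_A: L_0\to L.
\]
Let $\rho_A$ be the trace of the isotopy that rotates each cross-section of $A$ through the angle $\pi$ about the core of $A$, in a fixed direction. It exchanges the two components of $\partial A$, and thus reverses the orientation of $\partial A$. Since the complex does not depend on the orientation, we can regard $F(\rho_A)$ as an endomorphism of $\Kh(L)$.

\begin{prop}\label{prop:twist}
We have $F(\rho_A)=\pm(1+e)$, where $e=\pm F(u_A)F(c_A)$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:funct} we may choose the diagram $D$ of $L$. We draw $A$ as a flat strip along an immersed curve, using curls to obtain its framing. The cobordism $\rho_A$ has the following movie. Create two crossings $x$ and $x'$ between the edges of the strip by a second Reidemeister move. Keep $x'$ fixed, and slide $x$ once around the strip. When $x$ reaches the other side of $x'$, cancel the two crossings. During the slide, $x$ passes over or under other strands, each time by a third Reidemeister move. By Lemma~\ref{lem:R3}, we can take all the corresponding maps to be triangular with respect to $x$.

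Decompose each intermediate complex into four blocks $(i,j)$, according to the resolutions $i$ of $x$ and $j$ of $x'$. By (R2), the first map lands in the blocks $(0,1)$ and $(1,0)$, and the last map vanishes on $(0,0)$ and $(1,1)$. By Lemma~\ref{lem:local}, the maps in between preserve $j$, and by triangularity they do not decrease $i$. An element that leaves the block $(0,1)$ therefore enters $(1,1)$, stays there, and is killed at the end. No element leaves $(1,0)$. Hence $F(\rho_A)$ is the sum of two terms, obtained by composing the diagonal blocks for $(0,1)$ and for $(1,0)$.

In one of these blocks, both crossings are resolved along the strip. Every frame is then the diagram $D$ and every map is $\pm1$. This term is $\pm1$.

In the other block, both crossings are resolved into turnbacks. By (R2), (R3) and Lemma~\ref{lem:local}, this term is, up to an overall sign, the map of the following movie. A saddle joins the two edges of the strip, producing one long circle, and a small circle is born in the gap. The long circle then retracts along the strip while the small one grows behind it. Finally, what remains of the long circle dies, and a saddle turns the other circle into the two edges of the strip.

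Besides the product on $L_0$, this surface consists of two annuli in $A\times I$. Over the point $\theta$ of the core of $A$, the first closes off the cross-section of $A$ at some time $t_1(\theta)$, and the second recreates it at some time $t_2(\theta)>t_1(\theta)$. Deforming $t_1$ and $t_2$ linearly to constants gives an isotopy to $u_A\circ c_A$. By Theorem~\ref{thm:funct}, the second term is $\pm F(u_A)F(c_A)$.
\end{proof}

\begin{rem}
It would not be enough to know the two terms up to a sign at each vertex of the cube, since we will take powers of their sum. Lemma~\ref{lem:local} provides the overall signs.
\end{rem}

\section{The transverse invariant}\label{sec:psi}

We recall the odd invariant $\psi$, and we extract integers from it.

\subsection{Braids}

Let $\hat\beta$ be the closure of a braid $\beta$ around the $z$-axis, drawn with the last strand innermost. It is a transverse link, whose self-linking number $\selflink(\beta)$ is the exponent sum of $\beta$ minus the number of strands. Two closed braids are transversely isotopic if and only if they are related by isotopies through closed braids and by positive stabilizations and destabilizations~\cite{OSh,Wri}.

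\begin{defn}[Cf.~\cite{MdO}]
The class $\psi(\beta)\in\Kh(\hat\beta)$ is represented by a generator of the top exterior power of the oriented resolution of $\hat\beta$. It is defined up to sign.
\end{defn}

This generator is a cycle by (F2), since every edge leaving the oriented resolution is a merge. The next lemma goes back to~\cite{Pla,MdO}. We include a proof for the maps of Section~\ref{sec:local}.

\begin{lem}\label{lem:psi}
The following cobordisms between closed braids send $\psi$ to $\pm\psi$:
\begin{enumerate}
\item the trace of an isotopy through closed braids;
\item a positive destabilization;
\item the saddle that removes a positive crossing;
\item the death of an innermost strand without crossings.
\end{enumerate}
\end{lem}

\begin{proof}
Cases (2) and (4) follow from (R1) and (F2). In case (3), we make a saddle beside the crossing, which turns the crossing into a positive curl, and then we remove the curl. On the oriented resolution this is a split followed by a death, so (F2) applies.

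For (1), it suffices to consider the insertion of $\sigma_i^{\pm1}\sigma_i^{\mp1}$ and the relation $\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1}$. Indeed, the other braid-like Reidemeister moves are composites of these moves and their inverses. The composite is an isotopic cobordism because configuration spaces of points in the plane are aspherical. For the insertion, the saddle in (R2) merges two circles of the oriented resolution and kills $\psi$, so only the component $\pm 1$ contributes. For the braid relation, the oriented resolution is locally $000$. This summand is alone in its degree and takes no part in the cancellations, so the map is $\pm1$ on it.
\end{proof}

A \emph{page} is a half-plane bounded by the axis. A \emph{positive band} is a band with a positive half twist along an arc in a page that joins two strands. Attaching it inserts a conjugate of a generator $\sigma_i$ in the braid. A braid is \emph{quasipositive} if it is a product of such conjugates. It is \emph{strongly quasipositive} if it is a product of the elements
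\[
a_{ts}=(\sigma_{t-1}\cdots\sigma_{s+1})\,\sigma_s\,(\sigma_{t-1}\cdots\sigma_{s+1})^{-1},\qquad t>s.
\]
In that case $\hat\beta$ bounds its \emph{Bennequin surface}, made of one disc transverse to the axis for each strand and one positive band for each factor. This surface has Euler characteristic $-\selflink(\beta)$, so it has minimal genus by Bennequin's inequality. A transverse knot is (strongly) quasipositive if it is transversely isotopic to the closure of such a braid.

\begin{lem}\label{lem:positive}
Suppose that $\hat\beta'$ is obtained from $\hat\beta$ by adding the boundaries of small discs transverse to the axis, and then attaching positive bands. Let $W:\hat\beta'\to\hat\beta$ be the cobordism formed by these bands and discs. Then $F(W)\psi(\beta')=\pm\psi(\beta)$.
\end{lem}

\begin{proof}
We remove the bands by moves of types (1) and (3) in Lemma~\ref{lem:psi}, and the discs by moves of types (1) and (4).
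\end{proof}

\subsection{Evaluation on Seifert surfaces}

\begin{defn}
For a braid $\beta$ whose closure is a knot, let
\[
\cN(\beta):=\bigl\{\,|F(S)\psi(\beta)| \ :\ S \text{ is a Seifert surface of minimal genus for }\hat\beta\,\bigr\}.
\]
\end{defn}

\begin{prop}\label{prop:N}
If some isotopy from $\hat\beta$ to $\hat\beta'$ induces a map sending $\psi(\beta)$ to $\pm\psi(\beta')$, then $\cN(\beta)=\cN(\beta')$. In particular, $\cN$ is an invariant of transverse knots. If the transverse knot $\hat\beta$ is strongly quasipositive, then $1\in\cN(\beta)$.
\end{prop}

\begin{proof}
Let $W$ be the trace of the isotopy. An extension to an ambient isotopy gives a bijection $S\mapsto S'$ between the Seifert surfaces of minimal genus of the two knots, and $S'\circ W$ is isotopic to $S$ in $B^4$. Thus $F(S)\psi(\beta)=\pm F(S')\psi(\beta')$. Transverse invariance now follows from cases (1) and (2) of Lemma~\ref{lem:psi}. For the last statement we may assume that $\beta$ is strongly quasipositive. We then apply Lemma~\ref{lem:positive} to its Bennequin surface, viewed as a cobordism to the empty braid.
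\end{proof}

\subsection{Knotted bands}

All bands attached to a link are compatible with its orientation. Given a band $b$ and a knot $J$, let $b(J)$ be the band obtained by tying $J$ in $b$ inside a small ball, with the Seifert framing of $J$. Let $J_m$ be the connected sum of $m$ right-handed trefoils. Its maximal Thurston--Bennequin number satisfies $\TB(J_m)\ge 2m-1$.

\begin{prop}\label{prop:bands}
Let $b_1,\dots,b_r$ be disjoint bands attached to a closed braid $\hat\beta$. For every sufficiently large $m$, the bands $b_i(J_m)$ can be moved by an isotopy preserving $\hat\beta$ so that surgery along them gives a closed braid $\hat\beta'$ with the following properties:
\begin{itemize}
\item the cobordism $W:\hat\beta'\to\hat\beta$ formed by the bands satisfies $F(W)\psi(\beta')=\pm\psi(\beta)$;
\item $\selflink(\beta')=\selflink(\beta)+r$;
\item $\beta'$ is quasipositive if $\beta$ is.
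\end{itemize}
\end{prop}

\begin{proof}
Call a band \emph{braided} if it is a chain of $s$ small discs transverse to the axis and $s+1$ positive bands, for some $s\ge1$, where the first and last positive bands end on $\hat\beta$. Surgery along a braided band adds $s$ strands and $s+1$ conjugates of generators. By Lemma~\ref{lem:positive}, it is enough to make the bands $b_i(J_m)$ braided.

We begin with the cores. Project radially to a cylinder around the axis. We draw the angular coordinate vertically, and we view the diagram from the axis. We may assume that $\hat\beta$ is vertical outside small boxes containing its crossings, and that the cores avoid these boxes. After an isotopy, each core is a path of horizontal and vertical segments that starts and ends horizontally and contains a vertical segment. We can arrange that no two segments lie on a common line, that the horizontal ones avoid the levels of the boxes, and that the vertical ones avoid the projection of $\hat\beta$. Turning a crossing through a right angle where necessary, we also arrange that vertical segments always pass over horizontal ones.

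Each vertical segment can now be lifted to the axis and replaced by a small disc. Each horizontal segment lies in a page and can be replaced by a positive band. This is the usual passage to an arc presentation~\cite{Cro}. It gives braided bands $b_i'$ whose cores are isotopic to those of the $b_i$. Since both are compatible with the orientation, $b_i'$ differs from $b_i$ by some number of full twists.

We now correct the twisting. By a theorem of Rudolph~\cite{Rud95}, for every knot $J$ and every integer $f\le\TB(J)$, the annulus with core $J$ and framing $f$ is the Bennequin surface of a strongly quasipositive braid. After repeatedly discarding discs that meet only one band, this annulus arises by the construction above from a closed path of horizontal and vertical segments. Place a small copy of this path to the right of a vertical segment in the core of $b_i'$. Delete its leftmost vertical segment, and splice the two ends into the core. We obtain another braided band. Inside a small ball it is the annulus cut open, and outside the ball it does not depend on $J$ or $f$. It is therefore $b_i(J)$ with its framing changed by $f+c_i$, for an integer $c_i$ independent of $J$ and $f$. As soon as $2m-1\ge -c_i$ for all $i$, we can take $J=J_m$ and $f=-c_i$.
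\end{proof}

\section{Four Hopf fibres}\label{sec:hopf}

We exhibit a link with a symmetry that moves $\psi$.

\subsection{The link}

Consider the strongly quasipositive $4$-braid
\[
\beta:=(a_{31}a_{42})^2,\qquad \selflink(\beta)=0,
\]
and let $L:=\hat\beta$. Put $X=\sigma_2\sigma_1\sigma_3\sigma_2$. The braid relations give $X\sigma_1=\sigma_3X$ and $X\sigma_3=\sigma_1X$, and so
\[
a_{31}a_{42}=\sigma_1^{-1}X\sigma_3^{-1}=\sigma_1^{-2}X,\qquad \beta=\sigma_1^{-2}\sigma_3^{-2}X^2.
\]
Thus $L$ is the $2$-cable of the positive Hopf link, with framing $-1$ on both components. In other words, $L$ consists of four fibres of the negative Hopf fibration $\pi:S^3\to S^2$, two of them with the reversed orientation. We call their images in $S^2$ the \emph{corners}, and we give each corner a sign recording the orientation.

Identify $S^2$ with the quotient of $\bR^2$ by the group generated by the point reflections in the points of $\bZ^2$, so that the corners are the image of $\bZ^2$. Two disjoint arcs joining the corners in pairs are isotopic to the image of the lines
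\[
px-qy\in\bZ
\]
for a unique slope $p/q\in\mathbb{Q}\cup\{\infty\}$, written in lowest terms. Let $\Theta_{p/q}$ be the preimage of these arcs under $\pi$. It is a pair of annuli, and it is a Seifert surface for $L$ when both arcs join corners of opposite signs.

\begin{lem}\label{lem:vertical}
Every Seifert surface $S$ for $L$ has $\chi(S)\le0$. If $\chi(S)=0$, then $S$ is carried to some $\Theta_{p/q}$ by an isotopy preserving $L$.
\end{lem}

\begin{proof}
Any two components of $L$ have linking number $\pm1$, so no component of $S$ is a disc. Hence $\chi(S)\le0$, and in case of equality $S$ consists of two annuli, each joining two different components of $L$. These annuli are incompressible and boundary-incompressible in the exterior of $L$, which is a circle bundle over a four-holed sphere. Such a surface is isotopic to a vertical or a horizontal one~\cite[\S 1.2]{Hat}. A horizontal surface covers the base and has negative Euler characteristic, so $S$ is vertical.
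\end{proof}

The lemma applies to the Bennequin surface of $\beta$. We choose the identification of $S^2$ so that this surface is $\Theta_0$, and so that the corners $(0,0)$ and $(1,1)$ have the same sign. Then $\Theta_\infty$ is also a Seifert surface for $L$. By Lemma~\ref{lem:positive},
\begin{equation}\label{eq:one}
F(\Theta_0)\psi(\beta)=\pm1.
\end{equation}

\subsection{The symmetry}

The surfaces $\Theta_0$ and $\Theta_\infty$ lie over the horizontal and the vertical edges of the unit square, respectively. Write $\Theta_0=A\cup A'$, where $A$ lies over the bottom edge. Extend the rotation of $A$ through a full turn to an ambient isotopy supported near $A$, and let $\phi$ be the inverse of its final map. It is a diffeomorphism of $S^3$ that preserves the oriented link $L$.

\begin{prop}\label{prop:values}
There is an integer $n_0$ such that
\[
\bigl|F(\phi^k\Theta_\infty)\,\psi(\beta)\bigr|=|n_0+2k|\qquad\text{for all }k\ge0.
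\]
\end{prop}

\begin{proof}
In $B^4$, the surface $\phi^k\Theta_\infty$ is isotopic to $\Theta_\infty\circ\rho_A^{2k}$. By Proposition~\ref{prop:twist},
\begin{equation}\label{eq:power}
F(\phi^k\Theta_\infty)=\pm F(\Theta_\infty)(1+e)^{2k}.
\end{equation}

The surface $\Theta_\infty\circ u_A$ is the preimage of an arc in $S^2\times I$ that runs along the left, bottom and right edges of the square. Sliding this arc across the square to the top edge shows that $\Theta_\infty\circ u_A$ is isotopic to $A'$. Consequently $\Theta_\infty\circ u_A\circ c_A$ is isotopic to $A\cup A'$, and
\[
F(\Theta_\infty)\,e=\pm F(\Theta_0).
\]

Next, $\Theta_\infty\circ u_A\circ c_A\circ u_A$ is isotopic to the union of $A'$ and the torus $\partial(A\times[t_1,t_2])$, which lies closer to the boundary of $B^4$ than $A'$. Since $A$ and $A'$ are disjoint in $S^3$, we can move the torus inwards past $A'$. There we turn the direction of $[t_1,t_2]$ into the normal direction of $A$ in $S^3$. The torus becomes the boundary of a tubular neighbourhood of the core of $A$, which is an unknot. It thus has a movie consisting of a birth, a split, a merge and a death, and it induces zero by (F1). Therefore $F(\Theta_\infty)\,e^2=0$.

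Now \eqref{eq:power} becomes
\[
F(\phi^k\Theta_\infty)=\pm\bigl(F(\Theta_\infty)+2k\,F(\Theta_\infty)e\bigr).
\]
By \eqref{eq:one}, the number $\delta:=F(\Theta_\infty)\,e\,\psi(\beta)$ is $\pm1$. We take $n_0:=\delta\, F(\Theta_\infty)\psi(\beta)$.
\end{proof}

\section{Transverse knots}\label{sec:knots}

We attach bands to $L$ so that $\Theta_\infty$ is the only surface of Lemma~\ref{lem:vertical} that avoids them. We then compare the knots obtained from the images of these bands under the powers of $\phi$.

\subsection{The knot type}

Consider the three arcs in $S^2$ that are the images of the segments
\[
\ell_1=[(0,0),(1,0)],\qquad \ell_2=[(0,1),(1,1)],\qquad \ell_3=[(0,0),(1,3)].
\]
They connect the four corners in the pattern of a tree, and their interiors avoid $\pi(\Theta_\infty)$. Attach disjoint bands $b_1,b_2,b_3$ to $\Theta_\infty$ whose cores project to these arcs. We obtain an oriented surface of genus $2$ with connected boundary.

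Fix $g\ge2$ and put $r:=2g-1$. Attach further bands $b_4,\dots,b_r$ in small interlaced pairs, to obtain a surface of genus $g$ with connected boundary. For $m\ge2$, put
\[
K:=\partial\bigl(\Theta_\infty\cup b_1(J_m)\cup\dots\cup b_r(J_m)\bigr),
\]
and let $W:K\to L$ be the cobordism formed by the bands.

\subsection{Seifert surfaces}

The first half of the next proof is the classical analysis of Seifert surfaces of satellite knots, as in~\cite{Whi}.

\begin{prop}\label{prop:seifert}
The knot $K$ has genus $g$. Every Seifert surface $S$ of minimal genus for $K$ is isotopic to $\Theta_\infty\circ W$ in $B^4$, relative to $K$.
\end{prop}

\begin{proof}
Take the ball in which $J_m$ is tied in $b_i$, and remove from it a thin open tube around the band. We get a copy $V_i$ of the exterior of $J_m$, disjoint from $K$. Let $\Delta_i$ be a meridian disc of the tube. It meets $K$ in two points of opposite signs, and $\partial\Delta_i\subset\partial V_i$ is a meridian of $J_m$.

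\emph{Step 1: we can make $S$ disjoint from all the curves $\partial\Delta_i$.} Choose $S$ in its isotopy class so that it meets the tori $\partial V_i$ transversely in as few curves as possible. Since $S$ is incompressible and the exterior of $K$ is irreducible, none of these curves bounds a disc in $\partial V_i$. Moreover, no component of $S\cap V_i$ is a boundary-parallel annulus. Fix $i$. The curves of $S\cap\partial V_i$ are parallel, and it suffices to show that they are meridians.

Suppose that one of them bounds a disc in $S$. An innermost such disc compresses $\partial V_i$. As $J_m$ is non-trivial, it lies in the solid torus complementary to $V_i$, so its boundary is a meridian.

Otherwise, every component of $S$ cut along $\partial V_i$ has $\chi\le0$. The curve $\partial\Delta_i$ generates $H_1(V_i)$ and has linking number zero with $K$. Hence $S\cap V_i$ is trivial in $H_2(V_i,\partial V_i)$, and its boundary has equally many curves of each orientation. We can therefore replace $S\cap V_i$ by disjoint boundary-parallel annuli and obtain an oriented surface bounded by $K$, with no sphere components. Discarding its closed components gives a Seifert surface with Euler characteristic at least $\chi(S)-\chi(S\cap V_i)$. By minimality, $\chi(S\cap V_i)=0$, and so $S\cap V_i$ consists of essential annuli. An essential annulus in a knot exterior has meridional boundary unless the knot is a torus knot or a cable, and such knots are prime (see~\cite{BZ}). Since $J_m$ is composite, the curves are meridians.

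\emph{Step 2: we can make $S$ contain the bands.} By Step 1, the intersection $S\cap\Delta_i$ consists of circles and of a single arc joining the two points of $K\cap\Delta_i$. Such an arc is unique up to isotopy in $\Delta_i$. After an isotopy preserving $K$, the surface $S$ thus contains a short piece of $b_i(J_m)$ around its co-core. Another isotopy preserving $K$ stretches this piece over the whole band. We now have
\[
S=S'\cup b_1(J_m)\cup\dots\cup b_r(J_m),
\]
where $S'$ is a Seifert surface for $L$ whose interior is disjoint from the bands. Since $K$ has genus at most $g$, we have $\chi(S')=\chi(S)+r\ge0$. By Lemma~\ref{lem:vertical}, equality holds, so that $K$ has genus $g$. Furthermore, $S'$ is carried to some $\Theta_{p/q}$ by an isotopy preserving $L$.

\emph{Step 3: the slope is $\infty$.} Apply this isotopy to the cores of $b_1(J_m)$ and $b_3(J_m)$, and project them to $S^2$. Tying a local knot does not change the homotopy class of an arc in the exterior of $L$. We thus obtain paths that are homotopic to the images of $\ell_1$ and $\ell_3$ in the complement of the corners, and whose interiors avoid $\pi(\Theta_{p/q})$. They lift to paths in $\bR^2$ from $(0,0)$ to $(1,0)$ and to $(1,3)$, in whose interiors the function $px-qy$ takes no integer value. Hence
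\[
|p|\le1\qquad\text{and}\qquad|p-3q|\le1,
\]
which forces $q=0$.

In $B^4$, we can push $S'$ deeper than the bands, so that $S$ is isotopic to $S'\circ W$. The isotopy from $S'$ to $\Theta_\infty$ can then be performed without meeting the bands.
\end{proof}

\subsection{Effectiveness}

\begin{thm}[\emph{Effectiveness}]\label{thm:effective}
Let $g\ge2$ and $N\ge1$. There are quasipositive braids $\beta_1,\dots,\beta_N$ with $\selflink(\beta_j)=2g-1$, whose closures are isotopic knots of genus $g$, such that for $i\ne j$ no isotopy from $\hat\beta_i$ to $\hat\beta_j$ induces a map sending $\psi(\beta_i)$ to $\pm\psi(\beta_j)$. In particular, these transverse knots are pairwise non-isotopic.
\end{thm}

\begin{proof}
Let $n_0$ be as in Proposition~\ref{prop:values}, and put $k_j:=|n_0|+j$ for $1\le j\le N$. Apply Proposition~\ref{prop:bands} to the braid $\beta$ of Section~\ref{sec:hopf} and to each of the $N$ systems of bands $\phi^{k_j}(b_1),\dots,\phi^{k_j}(b_r)$. Choose one integer $m\ge2$ that is large enough for all of them. We obtain quasipositive braids $\beta_j$ with $\selflink(\beta_j)=r=2g-1$, and band cobordisms $W_j:\hat\beta_j\to L$ such that
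\[
F(W_j)\psi(\beta_j)=\pm\psi(\beta).
\]

The band $\phi^{k}(b_i)(J_m)$ is isotopic to $\phi^k(b_i(J_m))$. Up to an isotopy preserving $L$, the knot $\hat\beta_j$ with its bands is therefore the image of $K$ with its bands under $\phi^{k_j}$. In particular, all the $\hat\beta_j$ are isotopic to $K$ and have genus $g$.

Let $S$ be a Seifert surface of minimal genus for $\hat\beta_j$. By Proposition~\ref{prop:seifert}, transported by $\phi^{k_j}$, it is isotopic in $B^4$ to $(\phi^{k_j}\Theta_\infty)\circ W_j$. Proposition~\ref{prop:values} gives
\[
|F(S)\psi(\beta_j)|=\bigl|F(\phi^{k_j}\Theta_\infty)\psi(\beta)\bigr|=n_0+2k_j.
\]
We conclude that
\begin{equation}\label{eq:N}
\cN(\beta_j)=\{\,n_0+2|n_0|+2j\,\}.
\end{equation}
These sets are distinct, and the theorem follows from Proposition~\ref{prop:N}.
\end{proof}

\begin{thm}[\emph{Bennequin bound}]\label{thm:sqp}
For every $g\ge2$, there is a quasipositive transverse knot of genus $g$ in the standard contact $S^3$ that has self-linking number $2g-1$ and is not transversely isotopic to the closure of a strongly quasipositive braid.
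\end{thm}

\begin{proof}
Take any of the knots $\hat\beta_j$. The integer in \eqref{eq:N} is at least $2$, so $1\notin\cN(\beta_j)$. We conclude by Proposition~\ref{prop:N}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:sqp} is about transverse isotopy classes. It does not contradict the weaker conjecture that a topological knot type attaining the Bennequin bound has some strongly quasipositive representative.
\end{rem}

\subsection{The even invariant}

Our argument does not apply to Plamenevskaya's original class. In even Khovanov homology the torus in the proof of Proposition~\ref{prop:values} evaluates to $2$ instead of $0$, and a full rotation of a cable acts trivially~\cite{GLW}. Note also that the odd classes $\psi(\beta_j)$ are all primitive, by Lemma~\ref{lem:positive}, so the cobordism maps are essential in telling them apart. We do not know whether two transverse knots with the same classical invariants can be distinguished by the vanishing or the divisibility of $\psi$ alone.

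\end{document}
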